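\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim*}{Claim}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SL}{SL}

\title{On expanders, ghost projections, and the coarse Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

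\begin{document}
\maketitle

\begin{abstract}
We construct an expander that satisfies the coarse Baum--Connes conjecture. It has geometric property (T), and it also satisfies the maximal version of the conjecture. More generally, every sequence of finite connected graphs of bounded degree embeds isometrically in an expander with geometric property (T) that has the same coarse assembly maps. Thus expansion, the classical source of counterexamples to the conjecture, places no restriction on these maps. The construction adapts the collapsible expanding telescopes of Adiprasito, Lackenby, Souto and Yashfe.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

Our subject is the role of expander graphs in coarse index theory. For a metric space $X$ of bounded geometry, the coarse Baum--Connes conjecture predicts that the assembly map
\[
\mu\colon KX_*(X)\longrightarrow K_*(C^*(X))
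\]
from coarse $K$-homology to the $K$-theory of the Roe algebra is an isomorphism. The first counterexamples of bounded geometry were expanders $X=\bigsqcup_n X_n$, found by Higson \cite{Hig} and by Higson, Lafforgue and Skandalis \cite{HLS}. The spectral gap puts into $C^*(X)$ the projection $p$ onto the functions that are constant on each $X_n$. This projection is a \emph{ghost}, meaning that its matrix entries tend to zero. In those examples its class is not in the image of $\mu$. The proofs use more than expansion, and they leave the following question open.

\begin{problem}\label{prob:reduced}
Is every expander a counterexample to the coarse Baum--Connes conjecture? Does the class of $p$ always lie outside the image of $\mu$?
\end{problem}

\begin{rem}\label{rem:known}
Both answers are positive for various expanders made of finite quotients of a group \cite{Hig,HLS}, and for all expanders with girth tending to infinity \cite{WY1}. See \cite{CN} for an $\ell^p$ version. These arguments lift operators to infinite covering spaces. For an arbitrary expander, the method of \cite{HLS} gives only an alternative: either $\mu$ is not surjective, or the boundary assembly map (see \cite{FW}) is not injective.
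\end{rem}

There is a second assembly map $\mu_{\max}$, with values in the $K$-theory of the maximal Roe algebra. It is an isomorphism for some expanders, including those of large girth \cite{OY,WY2,CWY}. Willett and Yu introduced \emph{geometric property (T)}, a strong form of expansion, as an obstruction in this setting \cite{WY2,WY3}. Here too the known arguments use covering spaces; a recent $L^p$ version for box spaces is \cite{LY}.

\begin{problem}\label{prob:max}
Is every expander with geometric property (T) a counterexample to the maximal coarse Baum--Connes conjecture?
\end{problem}

One explicit example answers both problems in the negative.

\begin{thm}\label{thm:example}
There is an expander $X$ with geometric property (T) for which $\mu$ and $\mu_{\max}$ are isomorphisms. The group $K_0(C^*(X))$ is generated by classes of ghost projections, and $K_1(C^*(X))=0$.
\end{thm}

This is the simplest case of our second theorem, which says that any behavior of the assembly maps on a sequence of graphs also occurs on an expander. Below, $C^*_q$ denotes the quasi-local algebra.

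\begin{thm}\label{thm:universal}
Let $Y=\bigsqcup_n Y_n$ be any sequence of finite connected graphs of bounded degree. There is an expander $X=\bigsqcup_n X_n$ with geometric property (T), with isometric embeddings $Y_n\to X_n$, such that the inclusion $Y\to X$ induces isomorphisms on
\[
KX_*(\,\cdot\,),\qquad K_*(C^*_{\max}(\,\cdot\,)),\qquad K_*(C^*(\,\cdot\,)),\qquad K_*(C^*_q(\,\cdot\,)).
\]
In particular, $\mu$ has the same kernel and cokernel for $X$ as for $Y$, and so does $\mu_{\max}$. The statement also holds with ``superexpander'' in place of ``expander with geometric property (T)''.
\end{thm}

So there are superexpanders that satisfy the conjecture. In the other direction, a failure of injectivity on a sequence of graphs, such as the one announced in \cite{OAI}, can always be transferred to an expander with geometric property (T). We also obtain two further families of examples.

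\begin{cor}\label{cor:tww}
Every sequence of finite connected graphs of bounded degree and bounded twin-width embeds isometrically in an expander for which $\mu$ and $\mu_{\max}$ are isomorphisms.
\end{cor}

\begin{cor}\label{cor:spheres}
For each $d\ge3$ there are triangulated $d$-spheres whose dual graphs form an expander for which $\mu$ and $\mu_{\max}$ are isomorphisms.
\end{cor}

To our knowledge, no expander was previously known to satisfy the conjecture. The closest positive results concern either the maximal version, as above, or certain relative expanders \cite{DWY}, which are not expanders. It is easy for a space to satisfy the conjecture while merely \emph{containing} an expander $X$: both sides vanish for $X\times\N$.

The main idea comes from Adiprasito, Lackenby, Souto and Yashfe \cite{ALSY}. They showed that the mapping telescope of a tower of expanders is both collapsible and expanding, and used this to triangulate spheres. Similar graphs appear in \cite{BK,FvL}. We use the fact that the collapse is carried out by iterating a single $1$-Lipschitz map. This permits an Eilenberg swindle of the kind introduced for Roe algebras in \cite{HRY,Yu97}. A related vanishing of a ghost class, on warped cones, appears in \cite{KSV}. The levels of our main tower are a variant of Margulis' expanders \cite{Mar}.

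\subsection{Paper outline and organization}

Section~\ref{sec:prelim} collects definitions and the standard facts we need. In Section~\ref{sec:telescopes} we build $X$ from $Y$ and a tower of graphs, and show that $X$ inherits the expansion of the tower. Section~\ref{sec:K} shows that a Lipschitz collapse changes neither side of the assembly map. The results stated above are deduced in Section~\ref{sec:main}. The tower that gives geometric property (T) is treated last, in Section~\ref{sec:T}.

\section{Notation and preliminaries}\label{sec:prelim}

Graphs may have loops and multiple edges. We identify a connected graph with its vertex set, equipped with the path metric. The Laplacian is defined by $\langle\Delta\xi,\xi\rangle=\sum_{xy}|\xi(x)-\xi(y)|^2$, where the sum is over edges. We write $\chi_A$ for multiplication by the indicator function of a set $A$.

\subsection{Spaces of graphs}

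A \emph{space of graphs} is a disjoint union $X=\bigsqcup_{n\ge1}X_n$ of finite connected graphs with uniformly bounded degrees. It carries a metric that extends the path metrics and satisfies $d(X_n,X\setminus X_n)\to\infty$. All such metrics are coarsely equivalent. A convenient one is
\begin{equation}\label{eq:metric}
d(x,y)=(m+\diam X_m)+(n+\diam X_n)\qquad(x\in X_m,\ y\in X_n,\ m\ne n).
\end{equation}
We denote by $O$ the space of graphs in which every graph is a single vertex.

For a finite graph $G$ and a Banach space $B$, let $\gamma(G,B)$ be the least $\gamma\ge0$ such that every $u\colon G\to B$ satisfies
\[
\inf_{w\in B}\sum_{x\in G}\|u(x)-w\|^2\le\gamma\sum_{xy}\|u(x)-u(y)\|^2 .
\]
A space of graphs with $|X_n|\to\infty$ is an \emph{expander} if $\sup_n\gamma(X_n,\mathbb R)<\infty$. It is a \emph{superexpander} if $\sup_n\gamma(X_n,B)<\infty$ for every uniformly convex $B$.

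The \emph{propagation} of a matrix $a=(a_{xy})_{x,y\in X}$ is $\sup\{d(x,y):a_{xy}\neq0\}$. The matrix is \emph{block diagonal} if $a_{xy}=0$ whenever $x$ and $y$ lie in different graphs. Let $\cA(X)$ be the $*$-algebra of block diagonal complex matrices with bounded entries and finite propagation. It contains $\Delta$. A \emph{representation} of $\cA(X)$ is a unital $*$-homomorphism to the bounded operators on a Hilbert space.

\begin{defn}[\cite{WY2,WY3}]
The space $X$ has \emph{geometric property (T)} if there is $c>0$ such that, in every representation of $\cA(X)$, the spectrum of $\Delta$ lies in $\{0\}\cup[c,\infty)$.
\end{defn}

Expansion asks for this only in the representation on $\ell^2(X)$.

\subsection{Roe algebras}

We follow \cite{WYbook}. View a bounded operator $T$ on $\ell^2(X\times\N)$ as a matrix with entries $T_{xy}$ acting on $\ell^2(\N)$. It is \emph{locally compact} if $\chi_FT$ and $T\chi_F$ are compact for all finite $F\subset X$. It is \emph{quasi-local} if for every $\varepsilon>0$ there is $R$ such that $\|\chi_AT\chi_B\|\le\varepsilon$ whenever $d(A,B)>R$. It is a \emph{ghost} if $\|T_{xy}\|\to0$ as $(x,y)\to\infty$.

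Let $\C[X]$ be the $*$-algebra of locally compact operators of finite propagation. Its norm closure is the Roe algebra $C^*(X)$. Its enveloping $C^*$-algebra, which exists by \cite{GWY}, is $C^*_{\max}(X)$. The locally compact quasi-local operators form the $C^*$-algebra $C^*_q(X)$. There are canonical maps
\[
C^*_{\max}(X)\longrightarrow C^*(X)\longrightarrow C^*_q(X).
\]

The elements of $\C[X]$ with finitely many nonzero entries form an ideal. This ideal is an increasing union of $C^*$-algebras, so it has only one $C^*$-norm. Its closure in each of the three algebras is therefore a copy of the compact operators $\cK$.

\begin{lem}\label{lem:blocks}
Let $T'$ denote the block diagonal part of $T$. If $T\in\C[X]$, then $T-T'$ has finitely many nonzero entries. If $T\in C^*_q(X)$, then $T-T'$ is compact.
\end{lem}

\begin{proof}
The first statement holds because $d(X_n,X\setminus X_n)\to\infty$. For the second, fix $\varepsilon>0$ and take $R$ from the definition of quasi-locality. Let $U$ be the union of all but finitely many $X_n$, chosen so that these graphs are more than $R$ apart. Form a random set $A\subset U$ by including each of them independently with probability $\frac12$. The expectation of $\chi_AT\chi_{U\setminus A}$ is $\frac14\chi_U(T-T')\chi_U$, so $\|\chi_U(T-T')\chi_U\|\le4\varepsilon$. By local compactness, $T-T'$ differs from $\chi_U(T-T')\chi_U$ by a compact operator.
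\end{proof}

A partial isometry $W$ of finite propagation is a multiplier of all three algebras. For the maximal one, this follows from the identity
\[
T^*T=(WT)^*(WT)+\big((1-W^*W)T\big)^*\big((1-W^*W)T\big)
\]
in $\C[X]$, and the same identity for $W^*$.

\begin{fact}[{\cite[Section 2.7]{WYbook}}]\label{fact:K}
Let $\phi,\psi\colon A\to B$ be $*$-homomorphisms of $C^*$-algebras.
\begin{enumerate}
\item If $\phi(A)\psi(A)=0$, then $(\phi+\psi)_*=\phi_*+\psi_*$ on $K$-theory.
\item Let $W$ be a partial isometry in the multiplier algebra of $B$, with $W^*W\phi(a)=\phi(a)$ for all $a$. Then $(\Ad W\circ\phi)_*=\phi_*$, where $\Ad W(b)=WbW^*$.
\item Ranks give an isomorphism $K_0(\prod_n\cK)\cong\prod_n\Z$, and $K_1(\prod_n\cK)=0$.
\end{enumerate}
\end{fact}

\subsection{Assembly maps}

The Rips complex $P_R(X)$ has a simplex for each nonempty subset of $X$ of diameter at most $R$. By definition $KX_*(X)=\varinjlim_R K_*(P_R(X))$. Here $K_*$ is locally finite $K$-homology, which is invariant under proper homotopy.

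\begin{fact}[\cite{WYbook,GWY,Yu00}]\label{fact:assembly}
The maps $\mu$ and $\mu_{\max}$ are natural for inclusions of subspaces and invariant under coarse equivalence. The map $\mu$ is the composite of $\mu_{\max}$ with $K_*(C^*_{\max}(X))\to K_*(C^*(X))$. If $X$ embeds coarsely in Hilbert space, then $\mu$ is an isomorphism.
\end{fact}

\begin{lem}\label{lem:points}
For the space $O$ the three algebras coincide, and $\mu$ and $\mu_{\max}$ are isomorphisms. We have $K_1(C^*(O))=0$. The group $K_0(C^*(O))$ is generated by block diagonal projections, and the class of such a projection depends only on the ranks of its blocks.
\end{lem}

\begin{proof}
Write $O=\{o_1,o_2,\ldots\}$. Then $\C[O]$ is the increasing union of the $C^*$-algebras
\[
\cK\big(\ell^2(\{o_1,\ldots,o_m\}\times\N)\big)\oplus\prod_{n>m}\cK\big(\ell^2(\N)\big).
\]
Hence $C^*_{\max}(O)=C^*(O)$, and Lemma~\ref{lem:blocks} gives $C^*_q(O)=C^*(O)$. The description of the $K$-theory follows from Fact~\ref{fact:K}(3) and continuity. Since $O$ embeds coarsely in a line, Fact~\ref{fact:assembly} gives the rest.
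\end{proof}

\section{Towers, telescopes, and Lipschitz collapse}\label{sec:telescopes}

We need a metric form of collapsibility.

\begin{defn}\label{def:collapse}
Let $X$ be a space of graphs, and let $Y_n\subset X_n$ be induced subgraphs. We say that $X$ \emph{Lipschitz collapses} onto $Y=\bigsqcup_nY_n$ if there are maps $f\colon X_n\to X_n$ and integers $h_n\ge1$ such that:
\begin{enumerate}
\item $f$ sends adjacent vertices to adjacent or equal vertices,
\item $d(x,f(x))\le1$ for all $x$,
\item $f$ fixes $Y_n$ pointwise, and $f^{h_n}(X_n)=Y_n$.
\end{enumerate}
\end{defn}

No bound on $h_n$ is required. The map $f^{h_n}$ is a $1$-Lipschitz retraction, so $Y_n$ is connected and isometrically embedded in $X_n$.

\begin{defn}
A \emph{tower} is a finite or infinite sequence of finite connected graphs $H_0,H_1,\ldots$ of bounded degree, where $H_0$ has a single vertex $o$, together with surjections $\pi\colon H_{j+1}\to H_j$ that send adjacent vertices to adjacent or equal vertices. The elements of $\pi^{-1}(x)$ are the \emph{children} of $x$. The tower is \emph{$b$-ary} if it is infinite and every vertex has exactly $b$ children.

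The \emph{telescope} of the tower is the graph obtained from $\bigsqcup_jH_j$ by joining every vertex to its children. The vertices of $H_j$ have \emph{level} $j$. We set $\pi(o)=o$.
\end{defn}

This is the $1$-skeleton of the mapping telescope used in \cite{ALSY}. The map $\pi$ sends each edge of the telescope to an edge or a vertex.

\subsection{The telescope over a graph}\label{sec:construction}

Let $Y$ be a space of graphs with degrees at most $D$. Let $H=(H_j)_{j\ge0}$ be a $b$-ary tower with
\begin{equation}\label{eq:b}
b\ge4(D+1)^2.
\end{equation}
We place a truncated telescope over each vertex of $Y_n$, and make the telescopes taller towards a base point.

Choose $y_n\in Y_n$ and put $h_n=n+\diam Y_n$. In the Cartesian product of $Y_n$ with the telescope of $H$, let $X_n$ be the subgraph induced on
\[
\{(y,x): \operatorname{level}(x)+d(y,y_n)\le h_n\}.
\]
Thus an edge of $X_n$ moves one coordinate along an edge and fixes the other. We write $X(Y,H)=\bigsqcup_nX_n$.

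\begin{lem}\label{lem:collapse}
$X(Y,H)$ is a space of graphs with $|X_n|\to\infty$. It Lipschitz collapses onto the copy $Y\times\{o\}$ of $Y$.
\end{lem}

\begin{proof}
The degrees are bounded, and $|X_n|\ge b^{h_n}$. Since $h_n\ge\diam Y_n$, the graph $X_n$ contains $Y_n\times\{o\}$. The map $f(y,x)=(y,\pi(x))$ preserves $X_n$ and satisfies Definition~\ref{def:collapse}. It also shows that $X_n$ is connected.
\end{proof}

\subsection{Expansion}\label{sec:successors}

The collapse moves vertices down. To prove expansion we move them up.

Define the \emph{depth} of $(y,x)\in X_n$ to be $h_n-\operatorname{level}(x)$. The vertices of depth $0$ form the \emph{summit} $Z_n=\{y_n\}\times H_{h_n}$. For $y\ne y_n$, choose a neighbor $\sigma(y)$ that is closer to $y_n$, and put $\sigma(y_n)=y_n$. The map $\sigma$ is at most $(D+1)$-to-one. The \emph{successors} of a vertex $(y,x)\notin Z_n$ are the $b$ vertices
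\[
(\sigma(y),x'),\qquad x'\in\pi^{-1}(x).
\]
They lie in $X_n$, and their depth is one less than that of $(y,x)$. Each is joined to $(y,x)$ by a path of length at most $2$ in $X_n$, through $(\sigma(y),x)$. Any vertex is a successor of at most $D+1$ vertices.

\begin{prop}\label{prop:expansion}
There is a constant $C$, depending only on the degree bound of $X(Y,H)$, such that for all $n$ and all Banach spaces $B$,
\[
\gamma(X_n,B)\le5\,\gamma(H_{h_n},B)+C.
\]
\end{prop}

\begin{proof}
Let $u\colon X_n\to B$ and $w\in B$. Define nonnegative numbers $\alpha,\beta,e$ by
\[
\alpha^2=\sum_{v\notin Z_n}\|u(v)-w\|^2,\qquad
\beta^2=\sum_{v\in Z_n}\|u(v)-w\|^2,\qquad
e^2=\sum_{vv'}\|u(v)-u(v')\|^2,
\]
where the last sum is over the edges of $X_n$. Apply Minkowski's inequality over all pairs $(v,v')$ in which $v'$ is a successor of $v$:
\begin{align*}
\sqrt b\,\alpha&\le\Big(\sum_{(v,v')}\|u(v')-w\|^2\Big)^{1/2}+\Big(\sum_{(v,v')}\|u(v)-u(v')\|^2\Big)^{1/2}\\
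&\le\sqrt{D+1}\,(\alpha+\beta)+C_1e.
\end{align*}
The constant $C_1$ exists because each edge lies on boundedly many paths of length at most $2$. By \eqref{eq:b} we have $\sqrt b\ge2\sqrt{D+1}$, so $\alpha\le\beta+C_1e$. Hence $\alpha^2+\beta^2\le5\beta^2+2C_1^2e^2$. Finally, $\inf_w\beta^2\le\gamma(H_{h_n},B)\,e^2$.
\end{proof}

\section{$K$-theory of a Lipschitz collapse}\label{sec:K}

This section is devoted to the following invariance statement.

\begin{thm}\label{thm:invariance}
Suppose that $X$ Lipschitz collapses onto $Y$. Then the inclusion $\iota\colon Y\to X$ induces isomorphisms
\begin{enumerate}
\item $KX_*(Y)\to KX_*(X)$,
\item $K_*(A(Y))\to K_*(A(X))$, where $A$ is any of $C^*_{\max}$, $C^*$, $C^*_q$.
\end{enumerate}
\end{thm}

Give $X$ the metric \eqref{eq:metric}, and give $Y$ the restricted metric. Then $f$ is $1$-Lipschitz on all of $X$. So is the retraction $r\colon X\to Y$ that equals $f^{h_n}$ on $X_n$. In general $r$ moves points arbitrarily far and is not a coarse equivalence. We compare it with the identity by passing through the iterates of $f$.

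\subsection{Rips complexes}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}(1)]
Since $r\iota$ is the identity, it is enough to show that the inclusion $P_R(X)\to P_{R+1}(X)$ is properly homotopic to the map induced by $\iota r$.

If $F\subset X$ has diameter at most $R$, then $f^k(F)\cup f^{k+1}(F)$ has diameter at most $R+1$. So the simplicial maps $f^k,f^{k+1}\colon P_R(X)\to P_{R+1}(X)$ are linearly homotopic.

Divide $X$ into finite pieces: the set $\bigcup_{n\le R+1}X_n$, and the individual graphs $X_n$ with $n>R+1$. Distinct pieces are more than $R+1$ apart, so both Rips complexes are disjoint unions of the finite complexes spanned by the pieces. Each piece is preserved by $f$, and on it $f^k=\iota r$ for large $k$. Concatenating finitely many linear homotopies on each piece gives the required homotopy. It preserves the pieces, so it is proper.
\end{proof}

\subsection{A finite Eilenberg swindle}

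\begin{proof}[Proof of Theorem~\ref{thm:invariance}(2)]
Fix an injection $c\colon X\times\Z_{\ge0}\times\N\to\N$. For $k\ge0$ define an isometry $V_k$ of $\ell^2(X\times\N)$ by
\[
V_k\,\delta_{(x,i)}=\delta_{(f^k(x),\,c(x,k,i))}.
\]
These isometries are block diagonal and have pairwise orthogonal ranges. For $F\subset X$ they satisfy
\begin{equation}\label{eq:cover}
\chi_FV_k=V_k\,\chi_{f^{-k}(F)}.
\end{equation}
Let $V$ be the isometry that equals $V_{h_n}$ on the $n$-th block. Its range lies in $\ell^2(Y\times\N)$, and $\chi_FV=V\chi_{r^{-1}(F)}$. Since $r$ is $1$-Lipschitz with finite fibers, $\Ad V$ defines a $*$-homomorphism $\rho\colon A(X)\to A(Y)$. Extension by zero defines $\iota\colon A(Y)\to A(X)$. In the maximal case, both maps are first defined on the dense algebras and then extended by universality.

Both maps preserve the compact operators, so they descend to the quotients $\overline A=A/\cK$. On the compact operators, $\iota$ is the inclusion of a corner and induces an isomorphism on $K$-theory. By the five lemma, it suffices to prove that $\iota_*$ and $\rho_*$ are mutually inverse on the quotients.

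The composite $\rho\iota$ is conjugation by the restriction of $V$ to $\ell^2(Y\times\N)$. This is an isometry of propagation zero, since $f$ fixes $Y$. Thus $\rho_*\iota_*=\mathrm{id}$ by Fact~\ref{fact:K}(2). For the same reason $(\Ad V_0)_*=\mathrm{id}$. As $\iota\rho=\Ad V$, it remains to show that $(\Ad V)_*=(\Ad V_0)_*$ on $K_*(\overline A(X))$.

For an operator $T$ with diagonal blocks $T_n$, put
\[
\Phi(T)=\bigoplus_n\ \sum_{k=1}^{h_n-1}V_kT_nV_k^* .
\]

\begin{claim*}
$\Phi$ induces a $*$-endomorphism of $\overline A(X)$.
\end{claim*}

By orthogonality of the ranges, $\Phi$ is a $*$-homomorphism on block diagonal operators, and the $n$-th block of $\Phi(T)$ has norm at most $\|T_n\|$. That block is a finite sum, so it is compact when $T_n$ is. For block diagonal $T$, equation \eqref{eq:cover} gives
\[
\|\chi_F\Phi(T)\chi_{F'}\|\le\sup_k\|\chi_{f^{-k}(F)}\,T\,\chi_{f^{-k}(F')}\|.
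\]
We have $d(f^{-k}(F),f^{-k}(F'))\ge d(F,F')$ for every $k$. So $\Phi$ preserves quasi-locality and does not increase propagation.

The norm modulo $\cK$ of a block diagonal operator with compact blocks is $\limsup_n\|T_n\|$. Together with Lemma~\ref{lem:blocks}, this proves the claim for $C^*$ and $C^*_q$. The same lemma shows that $\Phi$ defines a $*$-homomorphism $\C[X]\to C^*_{\max}(X)/\cK$ that vanishes on operators with finitely many nonzero entries. It extends to $C^*_{\max}(X)$ and descends to the quotient. This proves the claim.

Now let $W$ be the operator that equals $\sum_{k=0}^{h_n-1}V_{k+1}V_k^*$ on the $n$-th block. It is a partial isometry, with initial projection $\sum_{k=0}^{h_n-1}V_kV_k^*$ on that block. Its propagation is at most $1$, because $d(f^k(x),f^{k+1}(x))\le1$. For block diagonal $T$,
\[
W\big(V_0TV_0^*+\Phi(T)\big)W^*=\Phi(T)+VTV^*.
\]
By Lemma~\ref{lem:blocks} and density, this identity holds throughout $\overline A(X)$. On each side the two homomorphisms being added are orthogonal. Fact~\ref{fact:K} now gives
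\[
(\Ad V_0)_*+\Phi_*=\Phi_*+(\Ad V)_*,
\]
and we cancel $\Phi_*$.
\end{proof}

\section{Expanders and assembly maps}\label{sec:main}

We can now deduce the statements of the introduction. We use one tower from Section~\ref{sec:T}, and another supplied by the following theorem of Lafforgue.

\begin{fact}[\cite{Laf08,Laf09}]\label{fact:Lafforgue}
Let $\Lambda$ be a cocompact lattice in $\SL_3(\mathbb Q_p)$, with a fixed finite generating set. For every uniformly convex Banach space $B$, the constants $\gamma(G,B)$ are bounded as $G$ ranges over the Cayley graphs of the finite quotients of $\Lambda$.
\end{fact}

\begin{cor}[Theorem~\ref{thm:universal}]
Every space of graphs $Y$ embeds isometrically, graph by graph, in an expander with geometric property (T), and also in a superexpander. In both cases the inclusion can be chosen to induce isomorphisms on $KX_*$ and on the $K$-theory of $C^*_{\max}$, $C^*$ and $C^*_q$.
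\end{cor}

\begin{proof}
By Lemma~\ref{lem:collapse} and Theorem~\ref{thm:invariance}, the inclusion of $Y$ in $X(Y,H)$ induces these isomorphisms for any $b$-ary tower $H$ satisfying \eqref{eq:b}. Theorem~\ref{thm:T} provides such a tower for which $X(Y,H)$ is an expander with geometric property (T).

For a superexpander, take $\Lambda$ as in Fact~\ref{fact:Lafforgue}. It is an infinite finitely generated linear group. After passing to a subgroup of finite index, it is residually a finite $\ell$-group for some prime $\ell$ \cite[Chapter 4]{Weh}. Chief factors of finite $\ell$-groups have order $\ell$, so there are normal subgroups $\Lambda=\Lambda_0>\Lambda_1>\cdots$ with all successive indices equal to $\ell$. Choose $m$ so that $b=\ell^m$ satisfies \eqref{eq:b}. The Cayley graphs $H_j$ of $\Lambda/\Lambda_{mj}$ form a $b$-ary tower, and $X(Y,H)$ is a superexpander by Proposition~\ref{prop:expansion}.
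\end{proof}

The assertion of Theorem~\ref{thm:universal} about kernels and cokernels follows by naturality.

\begin{cor}[Theorem~\ref{thm:example}]
There is an expander $X$ with geometric property (T) for which $\mu$ and $\mu_{\max}$ are isomorphisms, $K_0(C^*(X))$ is generated by ghost projections, and $K_1(C^*(X))=0$.
\end{cor}

\begin{proof}
Apply the previous corollary to $Y=O$. Then $X_n$ consists of the levels $0,\ldots,n$ of the telescope from Section~\ref{sec:T}, where we may take $q=2$. Lemma~\ref{lem:points} gives everything except the statement about ghosts.

Let $p_n$ be the projection of $\ell^2(X_n)$ onto the constants, and let $e_n$ be any finite rank projections on $\ell^2(\N)$. By the spectral gap, $\bigoplus_np_n$ is a norm limit of polynomials in $\Delta$. Hence $\bigoplus_np_n\otimes e_n$ lies in $C^*(X)$. It is a ghost, since its entries on $X_n$ have norm at most $1/|X_n|$. The homomorphism $\rho$ of Section~\ref{sec:K} sends it to a block diagonal projection whose $n$-th block has the same rank as $e_n$. Such projections generate $K_0(C^*(O))$, and $\rho_*=\iota_*^{-1}$ is an isomorphism.
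\end{proof}

\begin{rem}
For this $X$, the quotient of $C^*(X)$ by its ideal of ghosts induces the zero map on $K$-theory, and it is the second alternative of Remark~\ref{rem:known} that occurs. The covering arguments mentioned there do not apply. Every closed path in $X_n$ can be contracted through cycles of length at most $4$, so $X_n$ has no nontrivial connected cover that is isometric on large balls.

Expanders are also the source of the difference between Roe algebras and quasi-local algebras \cite{Oz,LZZ}. For this $X$, the inclusion $C^*(X)\to C^*_q(X)$ is an isomorphism on $K$-theory, by Theorem~\ref{thm:invariance} and Lemma~\ref{lem:points}.
\end{rem}

A \emph{contraction sequence} of a graph $G$ on $N$ vertices is a sequence of partitions of its vertex set, from the partition into singletons to the trivial one, in which each step merges two parts. Let $G_j$ be the simple quotient graph with $j+1$ parts. A family of graphs of bounded degree has \emph{bounded twin-width} exactly when it has contraction sequences in which all the $G_j$ have uniformly bounded degree; see \cite{BGKTW}.

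\begin{cor}[Corollary~\ref{cor:tww}]
Every space of graphs of bounded twin-width embeds isometrically, graph by graph, in an expander for which $\mu$ and $\mu_{\max}$ are isomorphisms.
\end{cor}

\begin{proof}
Let $G$ be one of the graphs, with $N$ vertices. Its quotients $G_0,\ldots,G_{N-1}$ form a finite tower in which every vertex has at most two children. Extend it by $N$ further copies of $G$, using identity maps. The top copy of $G$ is isometrically embedded in the telescope. Indeed, a path of length less than $N$ starting there meets only copies of $G$, so it projects to a walk in $G$ that is no longer.

These telescopes form a space of graphs $Y$ that Lipschitz collapses onto $O$. By Theorem~\ref{thm:invariance} and Lemma~\ref{lem:points}, both assembly maps are isomorphisms for $Y$. Now apply Theorem~\ref{thm:universal} to $Y$.
\end{proof}

\begin{rem}
The levels of a $b$-ary tower have bounded twin-width, as one sees by merging children one at a time. So Corollary~\ref{cor:tww} applies to the quotients modulo $3^n$ of a free subgroup of finite index in $\SL_2(\Z)$. These are expanders of large girth, and hence counterexamples to the conjecture \cite{WY1}. We do not know whether the twin-width assumption can be dropped from the corollary.
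\end{rem}

\begin{cor}[Corollary~\ref{cor:spheres}]
For each $d\ge3$ there are triangulated $d$-spheres whose dual graphs form an expander for which $\mu$ and $\mu_{\max}$ are isomorphisms.
\end{cor}

\begin{proof}
Take the graphs $X_n$ of Theorem~\ref{thm:example} and discard loops and repeated edges. They become the $1$-skeleta of mapping telescopes, which are collapsible by \cite{ALSY}. The barycentric subdivisions are collapsible simplicial $2$-complexes of bounded degree. The thickening theorem of \cite{ALSY} turns any such family into triangulated $d$-spheres whose dual graphs are uniformly quasi-isometric to the $1$-skeleta. Uniform quasi-isometries of bounded degree graphs preserve expansion (see again \cite{ALSY}), and they give a coarse equivalence of the two spaces of graphs. Fact~\ref{fact:assembly} completes the proof.
\end{proof}

\section{Telescopes with geometric property (T)}\label{sec:T}

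For geometric property (T) we need the metric that $X_n$ induces on its summit to be comparable with the summit's own metric. This fails for the usual towers of covering maps, where two children of one vertex may be far apart within their level. We therefore use division with remainder.

\subsection{An affine tower}

Let $\Gamma=\Z^3\rtimes\SL_3(\Z)$, viewed as a group of affine maps. It is generated by the finite set $S$ of maps $x\mapsto Ex+t$, where $t\in\{-1,0,1\}^3$ and $E$ is the identity or an elementary matrix with off-diagonal entry $\pm1$. The group $\Gamma$ has Kazhdan's property (T) \cite[Chapter 1]{BHV}. That is, there is $\kappa>0$ such that in every unitary representation $u$ of $\Gamma$,
\begin{equation}\label{eq:kazhdan}
\sum_{s\in S}\|\xi-u_s\xi\|^2\ge\kappa\,\|\xi-P\xi\|^2,
\end{equation}
where $P$ is the projection onto the invariant vectors.

Fix an integer $q\ge2$. Let $M_j$ be the graph on $(\Z/q^j\Z)^3$ with an edge from $x$ to $sx$ for each $x$ and each $s\in S$. Every $x\in M_{j+1}$ can be written uniquely as
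\[
x=qy+\epsilon,\qquad y\in M_j,\quad \epsilon\in\{0,\ldots,q-1\}^3,
\]
and we put $\pi(x)=y$. Write $d_j$ for the path metric of $M_j$.

\begin{lem}\label{lem:affine}
The graphs $M=(M_j)_{j\ge0}$ form a $q^3$-ary tower, and
\[
d_{j+1}(x,x')\le(q+1)\,d_j(\pi(x),\pi(x'))+2q .
\]
\end{lem}

\begin{proof}
We have $E(qy+\epsilon)+t=qEy+(E\epsilon+t)$, and the coordinates of $E\epsilon+t$ lie between $-q$ and $2q-1$. So $\pi$ sends this vertex to $Ey+t'$ for some $t'\in\{-1,0,1\}^3$, which is adjacent or equal to $y$. Thus $M$ is a tower.

For the inequality, $x$ is joined to $q\pi(x)$ by at most $q$ translations in $S$, and likewise for $x'$. An edge from $y$ to $Ey+t$ gives a path of length $q+1$ from $qy$, through $qEy$, to $q(Ey+t)$.
\end{proof}

\subsection{A spectral gap in every representation}

The following lemma is standard (compare \cite{WY3}), and its proof is short.

\begin{lem}\label{lem:rows}
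Let $X$ be a space of graphs, and let $a\in\cA(X)$ have all row sums equal to zero. There is $C$ such that $\|a\xi\|\le C\langle\Delta\xi,\xi\rangle^{1/2}$ for every vector $\xi$ in every representation of $\cA(X)$.
\end{lem}

\begin{proof}
Partition the edges that are not loops into finitely many matchings. Let $w_i$ be the permutation matrix that exchanges the ends of each edge of the $i$-th matching. Then
\begin{equation}\label{eq:squares}
\Delta=\sum_i(1-w_i)=\frac12\sum_i(1-w_i)^*(1-w_i).
\end{equation}
Let $R$ be the propagation of $a$. For each nonzero entry $a_{xy}$, choose a word of length at most $R$ in the $w_i$ whose $(x,y)$ entry is $1$. This writes $a$ as a finite sum $\sum_w\phi_ww$ over such words, with bounded diagonal matrices $\phi_w$. The row sums vanish, so $\sum_w\phi_w=0$ and $a=\sum_w\phi_w(w-1)$. Finally, \eqref{eq:squares} gives
\[
\|(w-1)\xi\|\le R\max_i\|(w_i-1)\xi\|\le R\sqrt2\,\langle\Delta\xi,\xi\rangle^{1/2}.\qedhere
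\]
\end{proof}

\begin{thm}\label{thm:T}
Let $Y$ be a space of graphs with degrees at most $D$, and let $q^3\ge4(D+1)^2$. Then $X=X(Y,M)$ is an expander with geometric property (T).
\end{thm}

The idea is to take a vector of small energy, make it exactly invariant on the summit using \eqref{eq:kazhdan}, and then extend it downwards by averaging over successors.

\begin{proof}
We use the notation of Section~\ref{sec:successors}, with $b=q^3$. Let $Z=\bigsqcup_nZ_n$ be the space of summits, each with its own path metric. Let $z_m\in\cA(X)$ be the diagonal projection onto the vertices of depth at most $m$, and put $z=z_0$.

\begin{claim*}
$z\cA(X)z=\cA(Z)$.
\end{claim*}

Consider a path of length at most $R$ in $X_n$ between two vertices of $Z_n$. It stays at levels at least $j=\max(h_n-R,0)$. Sending $(y,x)$ to the ancestor of $x$ at level $j$ turns it into a walk of length at most $R$ in $M_j$. Applying Lemma~\ref{lem:affine} at most $R$ times bounds the distance of its endpoints in $Z_n$ in terms of $R$ and $q$. So the two metrics on $Z$ have the same matrices of finite propagation, as claimed.

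Define $Q\in\cA(X)$ by $Q_{vv'}=1/b$ if $v'$ is a successor of $v$, and $Q_{vv'}=0$ otherwise. Its rows at the summit are zero. Fix a representation of $\cA(X)$ on a Hilbert space $\cH$.

\begin{claim*}
$Q$ acts on $\cH$ with norm at most $\frac12$.
\end{claim*}

Partition $Y$ into $D+1$ sets, on each of which $\sigma$ is injective. Splitting the rows of $Q$ accordingly gives $Q=Q_0+\cdots+Q_D$. Distinct rows of $Q_i$ have disjoint supports, so $bQ_iQ_i^*$ is a projection. Hence $\|Q\|\le(D+1)b^{-1/2}\le\frac12$, as claimed.

The group $\Gamma$ acts on $X$ through the second coordinate. This gives unitaries $u_g\in\cA(X)$ that commute with $z$. Put $\Delta_\Gamma=\sum_{s\in S}(1-u_s)^*(1-u_s)$. The difference $\Delta-\Delta_\Gamma$ is the Laplacian of the remaining edges, so it is positive on $\cH$, as in \eqref{eq:squares}. The Laplacian of $Z$ is $z\Delta_\Gamma$.

Let $\xi\in\cH$ and $e=\langle\Delta\xi,\xi\rangle^{1/2}$. With $P$ the projection onto the $\Gamma$-invariant vectors, set
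\[
\zeta=zP\xi,\qquad \eta=(1-Q)^{-1}\zeta=\sum_{i\ge0}Q^i\zeta .
\]
The vector $\zeta$ is $\Gamma$-invariant, and $\|z\xi-\zeta\|\le\kappa^{-1/2}e$ by \eqref{eq:kazhdan}. We have
\[
(1-Q)(\xi-\eta)=(1-z-Q)\xi+(z\xi-\zeta).
\]
The matrix $1-z-Q$ has zero row sums. So Lemma~\ref{lem:rows} gives
\begin{equation}\label{eq:close}
\|\xi-\eta\|\le Ce,
\end{equation}
where $C$ is independent of $\xi$ and of the representation.

\begin{claim*}
$\Delta\eta=0$.
\end{claim*}

By induction on $i$, the row sum of $Q^iz$ at a vertex is $1$ if the vertex has depth $i$, and $0$ otherwise. So the row sums of $L_m=\sum_{i\le m}Q^iz$ form the indicator function of the vertices of depth at most $m$. Depth changes by at most $1$ along an edge. Therefore, for $m>k$, the matrix $a=z_k\Delta L_m$ has zero row sums.

Since $a=az$, the matrix $a^*a$ lies in $z\cA(X)z=\cA(Z)$, and it too has zero row sums. The algebra $\cA(Z)$ is represented on $z\cH$, and the Laplacian of $Z$ annihilates $\zeta$. Lemma~\ref{lem:rows}, applied to $Z$, gives $a^*a\zeta=0$. Thus $z_k\Delta L_m\zeta=0$ whenever $m>k$.

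Letting $m\to\infty$, we find that $\Delta\eta$ is orthogonal to $z_k\cH$ for every $k$. But $\Delta\eta$ is the limit of the vectors $\Delta L_m\zeta\in z_{m+1}\cH$. This proves the claim.

If $\xi$ is orthogonal to $\ker\Delta$, the last claim and \eqref{eq:close} give
\[
\|\xi\|^2\le\|\xi-\eta\|^2\le C^2\langle\Delta\xi,\xi\rangle .
\]
So the spectrum of $\Delta$ lies in $\{0\}\cup[C^{-2},\infty)$ in every representation. Taking the representation on $\ell^2(X)$, and recalling that $|X_n|\to\infty$, shows that $X$ is an expander.
\end{proof}

\end{document}
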